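\documentclass[oneside,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gp}{gp}
\DeclareMathOperator{\inte}{int}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\et}{\text{\rm\'et}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{dfn}[lem]{Definition}

\begin{document}

\title{Torsors over seminormal monoid algebras}
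\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a flat affine group scheme of finite presentation over a commutative ring $R$, and let $M$ be a
positive seminormal affine monoid. Let $A$ be the quotient of $R[M]$ by a monomial ideal, assumed to come from a
radical ideal of $M$ unless $G$ is smooth. We prove that if $G$-torsors over polynomial rings over $R$ are extended from $R$,
then so are $G$-torsors over $A$. This follows from a criterion for individual torsors: for instance, a torsor over an
affine toric variety is trivial once it is trivial on each union of two adjacent orbits. As a consequence, Gubeladze's theorem on
projective modules over monoid algebras extends to Nisnevich torsors under totally isotropic reductive groups over unramified
regular rings. We also obtain a monic inversion theorem for normal monoids over arbitrary rings.
The case $M=\NN^n$ of the main theorem is due to A.~Stavrova.
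\end{abstract}

\maketitle

\section{Introduction}

An \emph{affine monoid} is a finitely generated submonoid $M$ of $\ZZ^n$. We write $\gp(M)$ for the group it generates and
$M^\times$ for its group of invertible elements. The monoid is \emph{positive} if $M^\times=0$. It is \emph{normal} if it contains
every $m\in\gp(M)$ having a positive multiple in $M$, and \emph{seminormal} if it contains every $m\in\gp(M)$ with $2m,3m\in M$.
A \emph{face} of $M$ is its intersection with a face of the cone $\RR_{\ge0}M$. An \emph{ideal} of $M$ is a subset
$I\subsetneq M$, possibly empty, such that $I+M\subseteq I$. It is \emph{radical} if it contains every $m\in M$ having a positive
multiple in $I$. For a commutative ring $R$, we consider the quotients
$$
A=R[M]/(I)
$$
of the monoid algebra by the span of the monomials from $I$. For $M=\NN^n$ these are the discrete Hodge algebras, and radical ideals
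give the square-free ones. For $M$ normal and $I=\emptyset$ they are the coordinate rings of affine toric varieties.

The theorem of D. Quillen and A. Suslin~\cite{Q,Sus} on projective modules over polynomial rings has been generalized along both of
these lines. T. Vorst~\cite{Vo} treated discrete Hodge algebras. J. Gubeladze~\cite{Gub88}, settling a conjecture of D. F. Anderson,
proved that finitely generated projective $R[M]$-modules are free if $R$ is a principal ideal domain and $M$ is seminormal.
R. G. Swan~\cite{Sw} extended this to the algebras $R[M]/(I)$ and to many regular rings $R$; see also~\cite[Ch. 8]{BG}.

For torsors under a group scheme $G$, the analog of Vorst's result was obtained by A. Stavrova~\cite[Theorem 1.1]{St19}:
if $G$-torsors over polynomial rings are extended from $R$, then the same holds over discrete Hodge algebras. Subsequent
work~\cite{St22,Ce24,Liu} has verified the hypothesis of her theorem for more and more rings $R$. However, her proof relies on all faces
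of $M$ being free monoids, and we know of no earlier analog of Gubeladze's theorem for a general group $G$, apart from the case of bundles
that are equivariant under the dense torus~\cite{BDP}. We prove such an analog, with no restrictions on $R$, $G$ or the topology
beyond those of~\cite{St19}.

\begin{thm}\label{thm:H1}
Let $G$ be a flat affine group scheme of finite presentation over a commutative ring $R$, and let $\tau$ be any Grothendieck topology
that is not finer than fppf, in the sense that $\tau$-coverings admit fppf refinements. Let $M$ be a positive affine monoid, let $I$ be an ideal of $M$, and set
$A=R[M]/(I)$. Assume that

(a) every face of $M$ disjoint from $I$ is seminormal (for example, $M$ is seminormal);

(b) $I$ is radical or $G$ is smooth.

\noindent Let $d$ be the largest rank of a face disjoint from $I$. If the map
$$
H^1_\tau(R[x_1,\ldots,x_d],G)\to H^1_\tau(R,G)
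$$
has trivial kernel (respectively, is bijective), then so does (respectively, so is) the map $H^1_\tau(A,G)\to H^1_\tau(R,G)$.
Both maps send all non-constant monomials to $0$.
\end{thm}

The assumptions are sharp. Whenever a pair $(M,I)$ violates (a), the statement fails for $\Gm$, and whenever $I$ is not radical,
it fails for $\mu_p$; see Remark~\ref{rem:sharp}. Monoids that are not finitely generated are covered by Remark~\ref{rem:limit}.

We deduce Theorem~\ref{thm:H1} from a statement about a single torsor, which needs no hypothesis on $R$ and allows
$M^\times\ne0$. Let $F$ be a face of $M$. Its \emph{test monoids} are the sets
$$
V=\{m\in\gp(F)\mid \ell(m)\ge0\},
$$
where $\ell$ runs over the linear forms that are non-negative on $F$ and define facets of $F$. If $F$ is a group, its only test monoid is
$V=F$. Thus $R[V]$ has the form $R[t_1^{\pm1},\ldots,t_r^{\pm1},x]$ or $R[t_1^{\pm1},\ldots,t_r^{\pm1}]$. If $F\cap I=\emptyset$,
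then $R[V]$ is an $A$-algebra by means of the map that kills the monomials outside $F$.

\begin{thm}\label{thm:criterion}
Let $G$ be a flat affine group scheme of finite presentation over a commutative ring $R$. Let $M$ be an affine monoid, and let $I$ be an
ideal of $M$ such that conditions (a) and (b) hold. An fppf $G$-torsor over $R[M]/(I)$ is trivial if and only if it becomes
trivial over $R[V]$ for every test monoid $V$ of every face disjoint from $I$.
\end{thm}

For a normal monoid $M\neq M^\times$, this amounts to saying that a torsor over the toric variety $\Spec R[M]$ is trivial once it is trivial on each
union of two adjacent torus orbits. Theorems~\ref{thm:H1} and~\ref{thm:criterion} are proved in~\S~\ref{sec:main}.

Now let $G$ be a reductive group scheme. It is called \emph{totally isotropic} if, Zariski locally, all simple factors of its adjoint
group are isotropic; see Definition~\ref{dfn:iso}. Without this condition torsors over polynomial rings need not be
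extended~\cite{BaSa}. We say that a Noetherian ring is \emph{unramified regular} if it is flat and geometrically regular over a Dedekind ring or a field.
Every regular ring containing a field is of this kind. The following is Gubeladze's theorem for reductive groups.

\begin{cor}\label{cor:regular}
Let $G$ be a totally isotropic reductive group scheme over an unramified regular ring $R$. Let $M$ be a seminormal affine monoid,
let $I$ be any ideal of $M$, and set $A=R[M]/(I)$.

(i) One has
$$
H^1_{Zar}(A,G)=H^1_{Nis}(A,G)\xrightarrow{\ \cong\ }H^1_{Nis}(R[M^\times],G).
$$
If $R$ is a field, these sets are trivial.

(ii) If $\QQ\subseteq R$, then $H^1_{\et}(A,G)\to H^1_{\et}(R[M^\times],G)$ has trivial kernel.

(iii) If $M$ is normal, then every generically trivial $G$-torsor over $R[M]$ is Zariski locally trivial.
\end{cor}

For $M=\NN^n$ and $R$ a domain containing an infinite field, (i) and (ii) give~\cite[Corollary 1.2]{St19}. If $R$ does not contain a field, the
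corollary relies on a recent preprint of F. Liu~\cite{Liu}; none of our other results does. By (ii), over an algebraically closed
field of characteristic $0$, all torsors under a reductive group over an affine toric variety with a fixed point are trivial.
For affine spaces this is a theorem of M. S. Raghunathan~\cite{Rag}.

Call $f\in R[M]$ \emph{monic} if, for the grading defined by some homomorphism $\lambda:M\to\NN$, the top homogeneous component of $f$ is
a monomial with coefficient~$1$. The Quillen--Suslin monic inversion theorem then takes the following form.

\begin{cor}\label{cor:monic}
Let $G$ be a totally isotropic reductive group scheme over any commutative ring $R$, and let $M$ be a normal affine monoid.
A $G$-torsor over $R[M]$ that becomes trivial after inverting a monic element is trivial. In particular,
$H^1_{\et}(R[M],G)\to H^1_{\et}(R[\gp(M)],G)$ has trivial kernel.
\end{cor}

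Corollaries~\ref{cor:regular} and~\ref{cor:monic} are proved in~\S~\ref{sec:reductive}.

Our proofs use neither Gubeladze's theorem nor his pyramidal descent. After a reduction to normal monoids by Milnor squares, similar to
the one in~\cite{Gub88,Sw}, we remove the inequalities defining $M$ one at a time. To do so, we write $R[M]$ as the degree zero part of a
multigraded polynomial ring, as in the construction of D. Cox~\cite{Cox}. We then apply graded forms of Quillen's patching~\cite{Q} and of
Horrocks' theorem~\cite{Hor}. This reverses the direction of~\cite{MMP}, where an equivariant Quillen--Suslin theorem is derived from
Gubeladze's. For $G=\GL_n$ it gives a short proof of the latter.

We do not prove Corollary~\ref{cor:regular} for ramified regular rings. There the Bass--Quillen conjecture is open already for
projective modules over $R[x]$, and Theorem~\ref{thm:H1} only shows that positive seminormal monoids present no further difficulty.
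Note also that the companion result~\cite[Theorem 1.3]{St19} on non-stable $K_1$-functors has no extension of this kind, since
$SK_1(k[M])$ can be non-zero for a field $k$ and a positive normal $M$~\cite{Gub95}.

\section{Monoid algebras as pull-backs}\label{sec:pullback}

Unless a topology is specified, a torsor is a right fppf torsor. Let $G$ be a flat affine group scheme of finite presentation, and let $E$ be a $G$-torsor
over a ring $A$. Then $E$ is an affine scheme, flat and finitely presented over $A$. For an $A$-algebra $B$, the torsor is trivial over $B$ if and only if
$E(B)\ne\emptyset$. The functor $E(-)$ preserves fibered products of $A$-algebras. The set $H^1_\tau(A,G)$ consists of the classes of
$\tau$-locally trivial torsors.

We refer to~\cite[Ch. 2]{BG} for basic facts on affine monoids. The monomial corresponding to $m\in M$ is denoted by $e^m$. The
normalization of $M$ is $\overline M=\gp(M)\cap\RR_{\ge0}M$, and $\inte(M)$ is the set of elements of $M$ that lie in no proper face.
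The faces of $M$ are affine monoids, the smallest one is $M^\times$, and $M$ is the disjoint union of their interiors. Each facet equals
$M\cap\ker\ell$ for a unique surjective homomorphism $\ell:\gp(M)\to\ZZ$ that is non-negative on $M$, called its \emph{support form}.
The monoid $\overline M$ is the set where all support forms are non-negative.

For a face $F$, killing the monomials outside $F$ defines a ring homomorphism $R[M]\to R[F]$, the \emph{projection}. It is left inverse to
the inclusion. If $F\cap I=\emptyset$ and $F\subseteq N\subseteq\gp(F)$, we always regard $R[N]$ as an algebra over $R[M]/(I)$ through this projection.

\begin{lem}\label{lem:int}
Let $M$ be an affine monoid, $z\in\inte(\overline M)$ and $m\in\gp(M)$. Then $kz-m\in M$ for all large $k$.
If $M$ is seminormal, then $\inte(M)=\inte(\overline M)$.
\end{lem}
\begin{proof}
Let $m_1,\ldots,m_s$ generate $M$. Write $z=\sum a_im_i$ and $m=\sum c_im_i$ with $a_i,c_i\in\ZZ$. Since $z$ is interior,
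$qz=\sum b_im_i$ for some positive integers $q,b_i$. For $k=uq+r$ with $0\le r<q$ we have $kz-m=\sum(ub_i+ra_i-c_i)m_i$, and the coefficients
are positive for large $u$.

In particular, $kz\in M$ for large $k$. If $M$ is seminormal, $k\ge 1$, and $jz\in M$ for all $j>k$, then $kz\in M$. By descending induction, $z\in M$.
\end{proof}

A \emph{complex} is a set $\Sigma$ of faces of $M$ that contains all faces of each of its members. Let $R[\Sigma]$ be the quotient of $R[M]$ by the
monomials lying in no member of $\Sigma$; thus $R[\emptyset]=0$. The complex of all proper faces is denoted by $\partial M$.

\begin{lem}\label{lem:square}
Let $F$ be a maximal member of a complex $\Sigma$, and let $\Sigma'=\Sigma\setminus\{F\}$. If $F$ is seminormal, then the projection to $F$ induces a
Cartesian square
$$
\xymatrix@R=20pt@C=35pt{
R[\Sigma]\ar[d]\ar[r]&R[\overline F]\ar[d]\\
R[\Sigma']\ar[r]&R[\partial\overline F].
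}
$$
\end{lem}
\begin{proof}
The vertical maps are surjective. Their kernels are the free $R$-modules on $\inte(F)$ and $\inte(\overline F)$. By Lemma~\ref{lem:int} the top map
identifies these kernels.
\end{proof}

The next argument is the one by which J. Moore showed that simplicial groups are Kan complexes.

\begin{lem}\label{lem:lift}
Let $N$ be an affine monoid, and let $G$ be an affine group scheme over $R[N^\times]$. Then $G(R[N])\to G(R[\partial N])$ is surjective.
\end{lem}
\begin{proof}
Let $F_1,\ldots,F_r$ be the facets of $N$. If $r=0$, there is nothing to prove. Consider the compositions
$$
\pi_i:R[\partial N]\to R[F_i]\to R[N]\to R[\partial N].
$$
They are commuting idempotent endomorphisms of the $R[N^\times]$-algebra $R[\partial N]$. Given $g_0\in G(R[\partial N])$, set
$g_i=g_{i-1}\pi_i(g_{i-1})^{-1}$ for $1\le i\le r$. By induction on $i$, one has $\pi_j(g_i)=1$ for all $j\le i$. The kernels of the $\pi_j$ have zero
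intersection and $G$ is affine, so $g_r=1$. Hence $g_0=\pi_r(g_{r-1})\cdots\pi_1(g_0)$. Each factor lifts to $G(R[N])$, because $\pi_i$
factors through $R[N]$.
\end{proof}

\begin{lem}\label{lem:normal}
Let $M$ be an affine monoid, let $I$ be an ideal of $M$, and let $G$ be a flat affine group scheme of finite presentation over $R[M^\times]$.
Assume conditions (a) and (b) of Theorem~\ref{thm:H1}. Let $E$ be a $G$-torsor over $R[M]/(I)$ that is trivial over $R[\overline F]$ for every face $F$
disjoint from $I$. Then $E$ is trivial.
\end{lem}
\begin{proof}
Let $\Sigma_I$ be the complex of faces disjoint from $I$. We show that $E(R[\Sigma])\ne\emptyset$ for every complex $\Sigma\subseteq\Sigma_I$, by
induction on its size. The empty complex is clear. Otherwise, take $F$ and $\Sigma'$ as in Lemma~\ref{lem:square}, and choose
$s\in E(R[\overline F])$ and $s'\in E(R[\Sigma'])$. Their images over $R[\partial\overline F]$ differ by an element of $G(R[\partial\overline F])$. By
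Lemma~\ref{lem:lift} we can modify $s$ so that the images coincide. Then $(s,s')$ is a point of $E(R[\Sigma])$.

If a face $F$ meets $I$, then by Lemma~\ref{lem:int} every element of $\inte(F)$ has a multiple in $I$. Hence the kernel of
$R[M]/(I)\to R[\Sigma_I]$ is zero if $I$ is radical. In general it is generated by nilpotent monomials, and by finitely many of them, since $\ZZ[M]$ is
Noetherian. So it is nilpotent. If $G$ is smooth, then so is $E$, and any point of $E(R[\Sigma_I])$ lifts to $R[M]/(I)$.
\end{proof}

\section{Graded rings and $G$-torsors}\label{sec:graded}

In this section $G$ is a flat affine group scheme of finite presentation over a commutative ring $R$. We begin with a graded form of
Quillen's patching. The argument is that of~\cite{Q}; compare~\cite[Theorem 8.11]{BG} for modules and~\cite[Theorem 3.2.5]{AHW},~\cite{Ce22} for torsors.

\begin{lem}\label{lem:patch}
Let $A=\bigoplus_{i\ge0}A_i$ be a graded $R$-algebra, and let $E$ be a $G$-torsor over $A$. Assume that $E$ is trivial over
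$A_0=A/\bigoplus_{i>0}A_i$, and that the set
$$
Q=\{f\in A_0\mid E(A_f)\ne\emptyset\}
$$
generates the unit ideal of $A_0$. Then $E$ is trivial.
\end{lem}
\begin{proof}
Clearly, $A_0Q\subseteq Q$, so it suffices to show that $f,h\in Q$ implies $f+h\in Q$. After inverting $f+h$, we may assume that $f,h$ generate the unit
ideal of $A_0$, and we have to show that $E$ is trivial.

Choose $s\in E(A_f)$ and $s'\in E(A_h)$. Multiplying them by elements of $G((A_0)_f)$ and $G((A_0)_h)$, we may assume that both reduce to the same
element of $E(A_0)$. Then $s=s'\theta$, where $\theta\in G(A_{fh})$ reduces to $1$ in degree $0$. For an element $y$ of an $A_{fh}$-algebra, let
$\theta(y)$ be the image of $\theta$ under the homomorphism $\sum a_i\mapsto\sum a_iy^i$, where $a_i$ has degree $i$. Thus $\theta(1)=\theta$ and $\theta(0)=1$. Set
$$
\psi(y,z)=\theta(y+z)\theta(y)^{-1}\in G(A_{fh}[y,z]).
$$
Let $C=A_h[y]$. Since $\psi(y,0)=1$, the pair $(1,\psi)$ is a point of $G$ over $C\times_{C_f}C_f[z]$. This ring is the direct limit of copies of
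$C[z]$ along the maps $z\mapsto fz$. As $G$ is finitely presented, $\psi(y,f^kz)$ lifts to $G(A_h[y,z])$ for all large $k$. Symmetrically,
$\psi(y,h^kz)$ lifts to $G(A_f[y,z])$ for all large $k$.

Fix such a $k$ and write $1=f^ka+h^kb$ with $a,b\in A_0$. Then
$$
\theta=\psi(h^kb,f^ka)\,\psi(0,h^kb).
$$
The first factor lifts to some $\theta'\in G(A_h)$, and the second to some $\theta''\in G(A_f)$. The sections $s(\theta'')^{-1}$ and $s'\theta'$ agree over
$A_{fh}$ and glue to a point of $E(A)$.
\end{proof}

\begin{dfn}
Let $B$ be an $R$-algebra, let $E$ be a $G$-torsor over $B[x]$, and let $s\in E(B[x^{\pm1}])$. A \emph{factorization} of $s$ over a $B$-algebra $C$ is a pair
$$
s_+\in E(C[x]),\qquad g_-\in\ker\bigl(G(C[x^{-1}])\xrightarrow{x^{-1}\mapsto0}G(C)\bigr)
$$
such that $s_+=sg_-$ over $C[x^{\pm1}]$.
\end{dfn}

The following lemma expresses the rigidity of the trivial torsor on the projective line. For reductive groups see~\cite[Proposition 3.1]{CF}. We include a
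proof that does not require smoothness.

\begin{lem}\label{lem:open}
For every $C$, the section $s$ has at most one factorization over $C$. There is an open subscheme $U\subseteq\Spec B$ such that a factorization over $C$
exists if and only if $\Spec C\to\Spec B$ factors through $U$.
\end{lem}
\begin{proof}
Use $s$ to glue $E$ with the trivial torsor over $B[x^{-1}]$. We obtain a $G$-torsor $\mathcal E$ over $\PP^1_B$ together with a point $1_\infty$ of its fiber
at infinity. A factorization over $C$ is the same thing as a section of $\mathcal E$ over $\PP^1_C$ with value $1_\infty$ at infinity. Since $G$ is affine,
$G(\PP^1_C)=G(C)$, which gives uniqueness.

All the data are finitely presented, so they descend to a Noetherian ring, and we may assume that $B$ is Noetherian. The scheme $\mathcal E$ is quasi-projective over $B$.
Hence the functor of its sections over $\PP^1$ is represented by an open subscheme of a Hilbert scheme~\cite[\S~4.c]{FGA}. Imposing the condition at infinity, we
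see that factorizations are represented by a monomorphism $U\to\Spec B$ that is locally of finite type. An \'etale monomorphism is an open
immersion~\cite[17.9.1]{EGA}. So it remains to prove that if $J\subseteq C$ is an ideal with $J^2=0$, and a factorization exists over $C/J$, then one exists over $C$.

Call a quasi-coherent sheaf on $\PP^1_C$ \emph{constant} if it is isomorphic to $N\otimes_C\OO$ for a $C$-module $N$. Such a sheaf has $H^0=N$ and $H^1=0$.
Therefore, by the five lemma, for any extension $\mathcal F$ of constant sheaves the map $H^0(\mathcal F)\otimes_C\OO\to\mathcal F$ is an isomorphism.
Write $\mathcal E_C=\Spec\mathcal A$ for a flat quasi-coherent algebra $\mathcal A$ on $\PP^1_C$. The sheaf $\mathcal A/J\mathcal A$ is constant, since $\mathcal E$ is trivial
over $\PP^1_{C/J}$. By flatness, $J\mathcal A\cong J\otimes_C\mathcal A/J\mathcal A$ is constant too. Hence $\mathcal A=H^0(\mathcal A)\otimes_C\OO$, that is,
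$\mathcal E_C\cong\PP^1_C\times_CZ$ over $\PP^1_C$ for an affine $C$-scheme $Z$. Now $1_\infty$ is a $C$-point of $Z$, and it defines the required section.
\end{proof}

The next lemma is a graded form of Horrocks' theorem. Its point is that a trivialization is obtained after localizing in degree zero only.

\begin{lem}\label{lem:horrocks}
Let $B$ be an $R$-algebra graded by a free abelian group $\Gamma$ of finite rank, and let $\mathfrak b\subseteq B$ be a homogeneous ideal. Extend the grading to
$B[x^{\pm1}]$ by giving $x$ an arbitrary degree. Let $E$ be a $G$-torsor over $B[x]_0$. Assume that there is $s\in E(B[x^{\pm1}]_0)$ whose image in
$E((B/\mathfrak b)[x^{\pm1}])$ comes from $E((B/\mathfrak b)[x])$. Then $E$ is trivial over $(B[x]_0)_f$ for some $f\in1+\mathfrak b_0$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:open} to the pull-backs of $E$ and $s$ to $B[x]$ and $B[x^{\pm1}]$. The complement of the resulting open set $U$ is the zero set of the ideal
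$$
\mathfrak a=\{h\in B\mid\Spec B_h\subseteq U\}.
$$
By assumption $s$ has a factorization over $B/\mathfrak b$, with $g_-=1$. Hence $\mathfrak a+\mathfrak b=B$.

Let $B'=\bigoplus_{\gamma\in\Gamma}Bu^\gamma$ be the group algebra of $\Gamma$ over $B$. Let $\alpha$ be the automorphism of $B'[x^{\pm1}]$ that fixes all $u^\gamma$
and multiplies each element of $B[x^{\pm1}]$ of degree $\gamma$ by $u^\gamma$. It preserves $B'$ and multiplies $x$ by a unit of $B'$. It is the identity on the rings
$B[x]_0$ and $B[x^{\pm1}]_0$, over which $E$ and $s$ are defined. Consequently, for any $h\in B'$ it takes a factorization of $s$ over $B'_h$ to a
factorization of $s$ over $B'_{\alpha(h)}$.

Let $h\in\mathfrak a$ have homogeneous components $h_\gamma$. Then $s$ has a factorization over $B'_{\alpha(h)}$, where $\alpha(h)=\sum h_\gamma u^\gamma$.
The image of $\Spec B'_{\alpha(h)}$ in $\Spec B$ is the union of the sets $\Spec B_{h_\gamma}$, so all $h_\gamma$ belong to $\mathfrak a$. Thus $\mathfrak a$ is
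homogeneous, and the equality $\mathfrak a+\mathfrak b=B$ provides an element $f\in\mathfrak a_0\cap(1+\mathfrak b_0)$.

Let $(s_+,g_-)$ be the factorization of $s$ over $B_f$. Since $\alpha(f)=f$, its image over $B'_f$ is fixed by $\alpha$, by uniqueness. This means that the homomorphism
$s_+:\OO(E)\to B_f[x]$ takes values in the degree zero part $(B[x]_0)_f$. So $E$ has a point over this ring.
\end{proof}

\section{Torsors over monoid algebras}\label{sec:main}

We now come to the main step, the case of a normal monoid.

\begin{thm}\label{thm:normal}
Let $G$ be a flat affine group scheme of finite presentation over $R$. Let $M$ be a normal affine monoid with facets $F_1,\ldots,F_r$, $r\ge1$, and support
forms $\ell_1,\ldots,\ell_r$. Set $V_i=\{m\in\gp(M)\mid\ell_i(m)\ge0\}$. If a $G$-torsor $E$ over $R[M]$ is trivial over $R[F_i]$ and over $R[V_i]$ for all $i$,
then $E$ is trivial.
\end{thm}
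\begin{proof}
Put $L=\gp(M)$. For a non-empty set $P\subseteq\{1,\ldots,r\}$ let $M_P=\bigcap_{i\in P}V_i$. We prove by induction on $|P|$ that $E$ is trivial over $R[M_P]$.
For $|P|=1$ this is assumed, and for $|P|=r$ it is the claim of the theorem. Let $|P|\ge2$, choose $n\in P$, and set $P'=P\setminus\{n\}$.

Let $\Gamma=\ZZ^P$, with basis $\varepsilon_i$, $i\in P$. Grade the ring $R[L][x_i,\ i\in P]$ by
$$
\deg x_i=\varepsilon_i,\qquad\deg e^m=-\sum_{i\in P}\ell_i(m)\varepsilon_i.
$$
Write it as $B[x]$, where $x=x_n$ and $B=R[L][x_i,\ i\in P']$. Let $\mathfrak b\subseteq B$ be the ideal generated by the $x_i$, $i\in P'$. Set
$$
H=\{m\in L\mid\ell_i(m)=0\text{ for all }i\in P'\},\qquad H_+=H\cap V_n.
$$
The rule $e^m\mapsto e^m\prod_{i\in P}x_i^{\ell_i(m)}$ gives identifications
$$
\begin{aligned}
R[M_P]&=B[x]_0,&\qquad R[M_{P'}]&=B[x^{\pm1}]_0,\\
R[H_+]&=(B/\mathfrak b)[x]_0,&\qquad R[H]&=(B/\mathfrak b)[x^{\pm1}]_0.
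\end{aligned}
$$
Under them, reduction modulo $\mathfrak b$ becomes the projection to the face $H_+$ of $M_P$, respectively, to the face $H$ of $M_{P'}$.

The composition $R[M]\to R[M_P]\to R[H_+]$ factors through the projection to $R[F_i]$ for any $i\in P'$. Hence there is $s_0\in E(R[H_+])$.
By the induction hypothesis there is $s\in E(R[M_{P'}])$. The images of $s_0$ and $s$ in $E(R[H])$ differ by an element of $G(R[H])$. This element lifts to
$G(R[M_{P'}])$, because the projection $R[M_{P'}]\to R[H]$ is split. So we may assume that the two images coincide. By Lemma~\ref{lem:horrocks}, the torsor $E$ is
trivial over $R[M_P]_f$ for some $f\in1+\mathfrak b_0$.

Now give $R[M_P]$ the non-negative grading defined by $\ell_n$. Its degree zero part is $R[M_P\cap\ker\ell_n]=B_0$. The torsor $E$ is trivial over this quotient
of $R[M_P]$, since $R[M]\to B_0$ factors through the projection to $R[F_n]$. The ideal $\mathfrak b_0$ is spanned by the monomials $e^m\in B_0$ such that
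$\ell_i(m)>0$ for some $i\in P'$. For such $m$ and $i$ one has
$$
R[M_{P\setminus\{i\}}]\subseteq R[M_P][e^{-m}],
$$
so $E$ is trivial over the latter ring by the induction hypothesis. These monomials, together with $f$, generate the unit ideal of $B_0$. By Lemma~\ref{lem:patch},
$E$ is trivial over $R[M_P]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $E$ be a torsor over $A=R[M]/(I)$ that is trivial over all the rings $R[V]$. By Lemma~\ref{lem:normal} it is enough to show that $E$ is trivial over
$R[\overline F]$ for every face $F$ disjoint from $I$. We use induction on the rank of $F$. If $F$ is a group, then $\overline F=F$ is a test monoid.

Otherwise, we apply Theorem~\ref{thm:normal} to $\overline F$. The corresponding monoids $V_i$ are the test monoids of $F$. A facet of $\overline F$ has the form
$\overline F\cap\ker\ell$, where $F'=F\cap\ker\ell$ is a facet of $F$. The map $A\to R[\overline F]\to R[\overline F\cap\ker\ell]$ factors through
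$A\to R[\overline{F'}]$. Hence $E$ is trivial over $R[\overline F\cap\ker\ell]$ by the induction hypothesis, and the theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:H1}]
Let $E$ be a $\tau$-locally trivial torsor over $A$, and let $E_0$ be its image over $R$. In the case of trivial kernel, assume that $E_0$ is trivial. In both cases it is
enough to show that $E\cong(E_0)_A$. The sheaf $\Isom((E_0)_A,E)$ is a torsor under $\Aut(E_0)$. The latter is an fppf form of $G$ over $R$, so it is flat, affine and
finitely presented, and it is smooth if $G$ is. By Theorem~\ref{thm:criterion} it suffices to check that $E$ and $E_0$ become isomorphic over $R[V]$, where $V$ is
a test monoid of a face $F$ disjoint from $I$.

This is clear if $F=0$. Otherwise, let $r\le d$ be the rank of $F$, and let $\ell$ be the support form defining $V$. Since $F$ is positive, its dual cone in
$\Hom(\gp(F),\RR)$ has dimension $r$. This cone has a subdivision into cones spanned by bases of the lattice $\Hom(\gp(F),\ZZ)$~\cite[\S~2.6]{Ful}. The form $\ell$ is
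primitive and spans an extremal ray, so it belongs to one of these bases, say $\lambda_1,\ldots,\lambda_r$. Then
$$
N=\{m\in\gp(F)\mid\lambda_j(m)\ge0\text{ for all }j\}\cong\NN^r
$$
satisfies $F\subseteq N\subseteq V$. The torsor $E_{R[N]}$ is $\tau$-locally trivial, and its restriction to the origin is $E_0$. The hypothesis of the theorem passes from
$R[x_1,\ldots,x_d]$ to its retract $R[x_1,\ldots,x_r]\cong R[N]$. Hence $E$ and $E_0$ are isomorphic over $R[N]$, and therefore over $R[V]$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $M$ be a positive affine monoid, $k$ a field, and $A=k[M]/(I)$.

Suppose that a face $F$ disjoint from $I$ is not seminormal. We recall Schanuel's construction of a non-trivial line bundle. Take $z\in\gp(F)\setminus F$ with
$2z,3z\in F$, and set $C=k[F+\NN z]$. Then $\mathfrak c=e^{2z}C$ is an ideal of both $C$ and $k[F]$, and $C^\times=k^\times$. The unit $1+e^z$ of $C/\mathfrak c$ does not lie
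in $k[F]/\mathfrak c$. By the Mayer--Vietoris sequence, $\Pic(k[F])\ne0$. As $k[F]$ is a retract of $A$, we get $\Pic(A)\ne0$. So the conclusion of Theorem~\ref{thm:H1}
fails for $\Gm$, although its hypothesis on polynomial rings holds.

Suppose that $I$ is not radical, and let $k=\mathbb F_p$. Fix a grading of $A$ in which all non-constant monomials have positive degree, and let $e^m$ be a non-zero nilpotent monomial
of the least degree. If $1+e^m=(1+\nu)^p$, then $\nu^p=e^m$. Then $\nu$ is a combination of nilpotent monomials, which is impossible for reasons of degree.
Hence $A^\times\ne(A^\times)^p$ and $H^1_{fppf}(A,\mu_p)\ne1$, whereas $H^1_{fppf}(k[x_1,\ldots,x_d],\mu_p)=1$.
\end{rem}

\begin{rem}\label{rem:limit}
Let $\tau$ be the Zariski, Nisnevich, \'etale or fppf topology, and assume the hypothesis of Theorem~\ref{thm:H1} for all $d$. Then the conclusion holds for any positive
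seminormal submonoid $M$ of a $\QQ$-vector space and any $I$ satisfying (b). Indeed, $M$ is the filtered union of the monoids $M\cap\overline{M'}$, where $M'$ runs over its finitely
generated submonoids. These monoids are positive and seminormal, and they are affine because $\overline{M'}$ is a finite $M'$-module. Finally, $H^1_\tau(-,G)$ commutes with
filtered direct limits.
\end{rem}

\section{Torsors under reductive group schemes}\label{sec:reductive}

\begin{dfn}\label{dfn:iso}\cite[Definition 1.1]{Ce24}
Let $G$ be a reductive group scheme over $S$. Write its adjoint group as $\prod_i\Res_{S_i/S}(G_i)$, where $i$ runs over the types of connected Dynkin diagrams, $S_i\to S$ is finite
\'etale, and $G_i$ has simple geometric fibers of type $i$. The group $G$ is \emph{totally isotropic} if, Zariski locally on $S$, each $G_i$ contains $\mathbf G_{m,S_i}$.
\end{dfn}

This property is stable under base change. We use the following known results.

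\begin{thm}\label{thm:known}
Let $G$ be a totally isotropic reductive group scheme over a commutative ring $B$.

(i) \cite[Theorem 4.2]{CF}, \cite[Corollary 2.2]{Ce24} A $G$-torsor over $B[x]$ that becomes trivial after inverting a monic polynomial is trivial.

(ii) \cite[Theorem 1.2]{CF} If $B$ is unramified regular, then every generically trivial $G$-torsor over $B$ is Zariski locally trivial.

(iii) If $B$ is unramified regular, then every generically trivial $G$-torsor over $B[x_1,\ldots,x_n]$ is extended from $B$. This
is~\cite[Corollary 5.5]{St22} or~\cite[Theorem 1.5]{Ce24} if $B$ contains a field, and~\cite[Theorem 1.16]{Liu} in general.

(iv) \cite{RR} If $B$ is a field of characteristic $0$, then every $G$-torsor over $B[x]$ is extended from $B$.
\end{thm}

Let $M$ be normal, and let $F$ be a facet of $M$ with support form $\ell$ and corresponding test monoid $V$. Then $\gp(F)=\ker\ell$, and hence
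\begin{equation}\label{eq:V}
R[V]\cong R[\gp(F)][x],\qquad R[V]_x=R[\gp(M)].
\end{equation}
Evaluation at $x=0$ induces the usual $R[M]$-algebra structure on $R[\gp(F)]$.

\begin{proof}[Proof of Corollary~\ref{cor:monic}]
We prove the second claim first, by induction on the rank of $M$. Let $E$ be trivial over $R[\gp(M)]$. If $M$ is a group, we are done. Otherwise, for each facet $F$, the torsor $E$
is trivial over $R[V]$ by~\eqref{eq:V} and Theorem~\ref{thm:known}~(i). Setting $x=0$, we see that it is trivial over $R[\gp(F)]$, and hence over $R[F]$ by the induction
hypothesis. By Theorem~\ref{thm:normal}, $E$ is trivial.

Now let $E$ be trivial over $R[M]_f$, where $f$ is monic with respect to $\lambda:M\to\NN$. Set $B=R[\gp(M)]$ and define $\delta:R[M]\to B[x]$ by
$\delta(e^m)=e^mx^{\lambda(m)}$. The leading coefficient of $\delta(f)$ is a unit of $B$. By Theorem~\ref{thm:known}~(i), $\delta^*E$ is trivial. Setting $x=1$, we conclude that $E$
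is trivial over $B$, and the second claim applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
We prove (i) and (ii) together. Let $E$ be a $G$-torsor over $A$, and let $E_0$ be its image over $R[M^\times]$. Assume either that $E$ is Nisnevich locally trivial, or that
$\QQ\subseteq R$ and $E_0$ is trivial. We claim that $E\cong(E_0)_A$. By Lemma~\ref{lem:normal}, applied to the group $\Aut(E_0)$ over $R[M^\times]$, it suffices to prove this over
$R[\overline F]$ for each face $F$ disjoint from $I$.

Write $\overline F\cong\overline F^{\,\times}\times N$ with $N$ positive and normal. Then $R[\overline F]=R'[N]$, where the Laurent polynomial ring
$R'=R[\overline F^{\,\times}]$ is unramified regular. Since $F\cap\overline F^{\,\times}=M^\times$, the restriction of $E_{R'[N]}$ to the origin is $(E_0)_{R'}$. By
Theorem~\ref{thm:H1} over $R'$, we only need to know that
$$
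H^1_\tau(R'[x_1,\ldots,x_n],G)\to H^1_\tau(R',G)
$$
is bijective for $\tau=Nis$, and has trivial kernel for the \'etale topology if $\QQ\subseteq R$. The first statement follows from Theorem~\ref{thm:known}~(iii), because Nisnevich
torsors are generically trivial. For the second, consider a torsor in the kernel, and let $K$ be the residue field at a generic point of $\Spec R'$. By induction on $i$, its restriction
to $x_{i+1}=\ldots=x_n=0$ is trivial over $K(x_1,\ldots,x_i)$: apply Theorem~\ref{thm:known}~(iv) to the field $K(x_1,\ldots,x_{i-1})$. So the torsor is generically trivial.
By Theorem~\ref{thm:known}~(iii) it is extended from $R'$, and hence trivial. This proves the claim, and with it (ii) and the bijection in (i). A Nisnevich torsor $E_0$ is Zariski locally trivial by
Theorem~\ref{thm:known}~(ii), so $H^1_{Zar}(A,G)=H^1_{Nis}(A,G)$.

To finish (i), let $R$ be a field, $B=R[M^\times]$, and let $E_0$ be a torsor over $B$ that is trivial over $B_f$ for some $f\ne0$. Choose $\lambda:M^\times\to\ZZ$ that is injective on the
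set of exponents occurring in $f$. Define $\delta:B\to B[x^{\pm1}]$ by $\delta(e^m)=e^mx^{\lambda(m)}$. Then $\delta(f)=x^jh$, where the leading and the constant coefficients of
$h\in B[x]$ are units. Since $x$ and $h$ generate the unit ideal, $\delta^*E_0$ can be glued with the trivial torsor over $B[x]_h$ to a torsor over $B[x]$. The latter is trivial by
Theorem~\ref{thm:known}~(i). Setting $x=1$, we see that $E_0$ is trivial.

For (iii), let $E$ be a generically trivial torsor over $R[M]$. By Theorem~\ref{thm:known}~(ii) and~\eqref{eq:V}, it is Zariski locally trivial over $R[\gp(M)]$ and over $R[\gp(F)]$ for every
facet $F$. In particular, it is generically trivial over $R[F]$. By induction on the rank, $E$ is Zariski locally trivial over $R[\gp(F)]$ for every face $F$. The schemes $\Spec R[\gp(F)]$ form a
stratification of $\Spec R[M]$, so $E$ is trivial over every residue field of $R[M]$. Being smooth, $E$ is Nisnevich locally trivial, and it remains to apply (i).
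\end{proof}

\end{document}
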